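\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Head}{\mathsf{Head}}
\newcommand{\Tail}{\mathsf{Tail}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\Explore}{\mathsf{Explore}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\len}{len}

\title{$\sqrt2$-Approximating Euclidean Minimum Spanning Tree\\ in the Streaming Setting}
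\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cost of the Euclidean minimum spanning tree (MST) in high-dimensional geometric streams. Points are inserted and deleted in an arbitrary order, and after one pass the algorithm must estimate the MST cost of the $n$ points that remain. Storing the points solves the problem exactly. What ratio can be guaranteed with sublinear space?

Chen, Cohen-Addad, Jayaram, Levi, and Waingarten (STOC'23) showed that some constant ratio is achievable, and that a ratio below $1.1035$ requires $\Omega(\sqrt n)$ space.

We prove that the answer is $\sqrt2$. For every $\eps>0$, we give a linear sketch that $(\sqrt2+\eps)$-approximates the MST cost of $n$ points of $[\Delta]^d$ with $n^{1-\Omega_\eps(1)}\poly(d\log\Delta)$ bits. Every fixed ratio below $\sqrt2$ requires $\Omega(n)$ bits, even without deletions and in dimension $O(\log n)$. More generally, the threshold for $\ell_p$ is exactly $2^{1/p}$ for all $1\le p\le2$. The algorithm stores the points that fall in a few oblivious Gaussian caps. After the pass, it reweights them in a data-dependent way so as to simulate adaptive range queries.
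\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

This paper concerns the {\em minimum spanning tree} (MST) problem in {\em dynamic geometric streams}. The input is a sequence of insertions and deletions of points of $[\Delta]^d$, which leaves a set $X$ of at most $n$ points. The algorithm reads the sequence once, and must then estimate the length of the shortest tree spanning $X$.

MST is one of the problems for which Indyk \cite{Indyk04} introduced this model. In constant dimension, Frahling, Indyk, and Sohler \cite{FIS05} obtained a $(1+\eps)$-approximation in polylogarithmic space. Their space is exponential in $d$, so it gives no saving once $d=\Omega(\log n)$. In high dimensions, a long line of work \cite{Indyk04,AIK08,CJLW22} reduced the ratio to $\widetilde O(\log n)$. Since all of $X$ can be stored in $n\cdot\poly(d\log\Delta)$ bits, the basic question is the following.
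\begin{quote}
{\em How well can the cost of a high-dimensional Euclidean MST be approximated in one pass and sublinear space?}
\end{quote}

Determining the best one-pass ratio is the first of the two questions posed by Chen, Cohen-Addad, Jayaram, Levi, and Waingarten \cite{CCJLW23}. They gave an $O(\delta^{-2}\log(1/\delta))$-approximation in $n^{O(\delta)}$ space, and hence an unspecified constant ratio in sublinear space. They also proved that a ratio below $1.1035$ requires $\Omega(\sqrt n)$ space. To our knowledge these are the best bounds known. They leave room for any answer between $1+\eps$ and a large constant.

We show that the answer is $\sqrt2$, and that it is $2^{1/p}$ when distances are measured in $\ell_p$ with $1\le p\le 2$. The algorithm is our main result.

\begin{tcolorbox}[colback=black!10,colframe=black!10,arc=0pt]
\begin{theorem}\label{thm:main}
Fix $p\in[1,2]$ and $\eps\in(0,1)$. There is a randomized one-pass algorithm for dynamic streams that, with high probability, outputs a $(2^{1/p}+\eps)$-approximation of the $\ell_p$ MST cost. It is a linear sketch of $n^{1-\Omega(\eps^{18})}\poly(d\log\Delta)$ bits.
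\end{theorem}
\end{tcolorbox}

The degree of the polynomial is an absolute constant. A short reduction shows that the ratio cannot be improved.

\begin{theorem}\label{thm:lower}
Fix $p\in[1,2]$ and $\eps\in(0,1/3)$. A one-pass algorithm that outputs a $(2^{1/p}-\eps)$-approximation of the $\ell_p$ MST cost with probability $2/3$ needs $\Omega(\eps n)$ bits. This holds for insertion-only streams of points of $\{0,1\}^d$, with $d=O(\eps^{-2}\log n)$.
\end{theorem}

The second question of \cite{CCJLW23} is how many passes a $(1+\eps)$-approximation needs. Their algorithm uses $\widetilde O(1/\eps)$ passes. Theorem~\ref{thm:lower} rules out one pass in sublinear space, and a by-product of our proof is that two passes are enough.

\begin{theorem}\label{thm:two}
Fix $p\in[1,2]$ and $\eps\in(0,1)$. Two passes over a dynamic stream and $n^{1-\Omega(\eps^2)}\poly(d\log\Delta)$ bits suffice to $(1+\eps)$-approximate the $\ell_p$ MST cost with high probability.
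\end{theorem}

We have not optimized the exponents, and we do not determine the best space for a given ratio above the threshold. Section~\ref{sec:overview} outlines the proofs.

\subsection{Further Related Work}

The constant $\sqrt2$ is also the threshold for the Euclidean diameter in insertion-only streams with $\poly(d)$ space \cite{AS15}. For the diameter in dynamic streams, polynomial space lower bounds appear in \cite{KPSW25,PSW26}. Giliberti and Hajiaghayi \cite{GH26} give a $(\sqrt3+\eps)$-approximation of the diameter in sublinear space. Their algorithm, like ours, combines a random sample, geometric filters, and sparse recovery. Chen, Khanna, and Tan \cite{CKT23} study MST estimation in a different model, where the stream lists the pairwise distances of a general metric.

\section{Technical Overview}\label{sec:overview}

We describe the Euclidean case and suppress factors of $1+O(\eps)$.

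\subsection{Background}

Let $G_r$ be the graph that joins points of $X$ at distance at most $r$. The MST cost is the integral over $r$ of the number of components of $G_r$, less one. Components can be counted by exploring from a random point and returning the reciprocal of the size of its component \cite{CRT05}. In a metric, an exploration that travels far may be abandoned, since the component is then expensive to span and the loss can be charged to it \cite{CS09}. In \cite{CCJLW23}, the radius of the exploration is adapted to the local density of points. We use all three ideas.

An exploration is adaptive, whereas a sketch must decide in advance what to keep. For maximum directed cut, Saxena, Singer, Sudan, and Velusamy \cite{SSSV25} overcome this by sampling vertices at a small polynomial rate, so that enough constant-size explorations are sampled in full. Azarmehr, Behnezhad, Ferrante, and Saneian \cite{ABFS25} handle unbounded degrees. They treat high- and low-degree vertices separately and use Horvitz--Thompson weights \cite{HT52}. To bound the variance, they separate a few strongly correlated pairs from many weakly correlated ones. Our variance bound has the same form, and our two-pass algorithm uses this kind of sampling directly.

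In a graph stream, a sampled vertex sees all its edges. In a point stream, a sampled point does not see the neighbors that arrived before it. The difficulty in one pass is therefore to learn that a point has {\em no} further neighbors.

\subsection{Our Techniques}

\paragraph{Hubs.} Take $n$ nearly orthogonal unit vectors. Their MST costs $\sqrt2\,n$, and adding the origin reduces the cost to $n$. A small sketch cannot remember whether one particular point is present, and this gives Theorem~\ref{thm:lower}. The task is to lose nothing more.

\paragraph{Light points.} Draw a sublinear sample $A\subseteq X$, and let $R(v)$ be the distance from $v$ to $A$. Few points are closer to $v$ than $R(v)$. Connecting $v$ to $A$ costs $R(v)$, and we discount this price to $R(v)/\sqrt2$. This is the only place where the factor $\sqrt2$ is lost. In the discounted problem we only count components of $G_r$ whose points all have $R(v)>\sqrt2\,r$. A charging argument reduces this to explorations that make $O(\eps^{-2})$ adaptive queries of the form ``list the points within distance $R(x)/\sqrt2$ of $x$''.

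\paragraph{Answering queries with caps.} We map the points to a unit sphere by a map $\phi$ that nearly preserves small distances up to scaling. For a Gaussian vector $g$, we store the points in the cap $\ip{g,\phi(u)}\ge\tau$, which are a polynomially small fraction of $X$ in expectation. Suppose that a vector $h(x)$ has inner product $\Omega_\eps(1)$ with $\phi(u)$ for every $u$ in the query ball around $x$. If the mean of $g$ were a large multiple $\lambda h(x)$, each such $u$ would very likely be stored. We can simulate this change of mean after the pass, by multiplying by a likelihood ratio. With a fresh cap for each query, we can simulate a whole adaptive exploration.

\paragraph{Decorrelating the weights.} The weights of $x$ and $y$ have expected product $\exp(\lambda^2\ip{h(x),h(y)})$. So we need $\ip{h(x),h(y)}$ to be small for almost all pairs, and the choice $h=\phi$ can fail badly. However, the sketch does not depend on $h$, and we may choose $h$ using a sample of the data. We let $h(x)$ be what remains of $\phi(x)$ after projecting out constantly many directions, taken from a short list. An energy argument makes almost all inner products small.

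The projection must leave $h(x)$ longer than the query radius. If it does not, then $\phi(x)$ lies within the query radius of one of $O(n^{1/4})$ centers. A Euclidean ball of radius $1$ contains only $O(1/\eps)$ points at mutual distance $\sqrt2+\eps$. Hence each center accounts for few light points. The discount needed for this step is exactly the one forced by hubs.

\section{Preliminaries}

\paragraph{The problem.} Distances between input points are measured in $\ell_p$, and $B(x,r)$ is the closed $\ell_p$ ball. We write $\opt$ for the MST cost of $X$. An $\alpha$-approximation is a number in $[\opt,\alpha\cdot\opt]$. For a finite set $P$, let $\cc_P(r)$ be the number of components of the graph that joins points of $P$ at distance at most $r$. For $P=X$ we call this graph $G_r$ and write $\cc(r)$. The following is immediate from Kruskal's algorithm.

\begin{proposition}\label{prop:kruskal}
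In a connected graph with nonnegative weights, the MST edges of weight at most $r$ form a spanning forest of the subgraph of all edges of weight at most $r$. If this subgraph has $k(r)$ components, the MST costs $\int_0^\infty(k(r)-1)\,dr$.
\end{proposition}

\paragraph{Streaming setting.} Each update inserts an absent point of $[\Delta]^d$ or deletes a present one. The algorithm knows an upper bound $n\le\Delta^d$ on the size of the final set $X$. Space is the number of bits kept between updates, including stored randomness. We use two standard linear sketches \cite{FIS05,JST11,CF14}.

\begin{proposition}\label{prop:sketch}
Consider an integer vector under updates, with dimension and entries bounded by $u$, and let $\beta>0$.
\begin{enumerate}
\item {\em (Sparse recovery.)} A sketch of $s\cdot\poly\log(u/\beta)$ bits returns the vector if it has at most $s$ nonzero entries, and otherwise reports overflow. It errs with probability at most $\beta$.
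\item {\em (Sampling.)} If the vector is nonzero, a sketch of $\poly\log(u/\beta)$ bits returns an index whose law is within total variation distance $\beta$ of uniform on the support.
\end{enumerate}
\end{proposition}

We call $s$ the {\em capacity}. We take $\beta=(nd\Delta)^{-10}$. At a total cost of $o(1)$ in probability, we may then treat all recoveries as correct and all samples as independent and uniform.

\section{Basic Setup}

\subsection{Constants}

We assume that $\eps\le0.01$ and that $1/\eps$ is an integer. We prove the theorems with $O(\eps)$ in place of $\eps$ in the ratio, where the hidden constant is absolute. Asymptotic notation in $n$ hides factors that depend only on $\eps$. We assume that $n$ is large in terms of $\eps$, since otherwise we can recover $X$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{2.1}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$t$&$\eta$&$\kappa$&$\gamma$&$m$&$M$&$N$&$\lambda$&$\tau$\\\hline
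$\dfrac4{\eps^2}$&$\dfrac{\eps^4}{128t}$&$\dfrac{\eta^3}{20}$&$\dfrac{2^{1/p}}{1-7\eps}$&$\lceil n^{2\kappa}\rceil$&$\lceil n^{\eta^2/4}\rceil$&$\lceil n^{5\kappa}\rceil$&$\eta\sqrt{\dfrac{\ln n}{8t}}$&$\dfrac{\lambda\eps^2}4$\\\hline
\end{tabular}
\caption{Parameters of the one-pass algorithm.}
\end{table}

\begin{itemize}
\item $\kappa$ is the saving in the space exponent, and $\gamma$ is the discount.
\item An exploration makes at most $t$ queries, and stops once it finds more than $m$ points.
\item $M$ sampled points are used to push most inner products below $\eta$.
\item $\tau$ is the threshold of a cap, $\lambda$ is the size of the mean shift, and $N$ is the number of repetitions.
\end{itemize}
These choices give
\begin{equation}\label{eq:params}
\theta:=e^{-\tau^2/2}=n^{-10\kappa},\qquad e^{t\lambda^2\eta}=n^{5\kappa/2},\qquad e^{t\lambda^2}=n^{\eta^2/8}.
\end{equation}
The rest of this section and Section~\ref{sec:offline} hold for any constants $\kappa\in(0,1/8]$ and $\gamma\in[1,3]$, with $t=4/\eps^2$ and $m=\lceil n^{2\kappa}\rceil$. We use this freedom for Theorem~\ref{thm:two}.

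\subsection{Removing the Long Edges}

For a length $L>0$, let
\[
\Head=\int_0^L\cc(r)\,dr,\qquad \Tail=\int_L^\infty(\cc(r)-1)\,dr,\qquad\text{so that}\quad\Head+\Tail=\opt+L.
\]
Randomly shifted grids, as in \cite{Indyk04}, estimate $\Tail$ for a small $L$.

\begin{lemma}\label{lem:coarse}
There is a linear sketch of $n^{1-\kappa}\poly(d\log\Delta)$ bits that, with probability at least $0.99$, either recovers $X$ or returns $L\in[1,4d\Delta/\eps]$ and $\widehat\Tail$ such that
\[
L\le\opt/n^{1-\kappa}\qquad\text{and}\qquad\Tail-2\eps\,\opt\le\widehat\Tail\le\Tail.
\]
\end{lemma}
\begin{proof}
Let $\Lambda\in[\Delta,2\Delta)$ be a power of two, and let $s$ be uniform in $\{0,\dots,\Lambda-1\}^d$. For $w=1,2,4,\dots,2\Lambda$, let $Y_w$ be the image of $X$ under $x\mapsto w\lfloor(x+s)/w\rfloor$. For each $w$, we sketch the multiplicities of this image with capacity $K=\lceil200d^2n^{1-\kappa}/\eps\rceil$. Let $w$ be the smallest value with $|Y_w|\le K$. It exists because $|Y_{2\Lambda}|\le1$. If $w=1$, we have recovered $X$. Otherwise we put $Y=Y_w$ and return
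\[
L=dw/\eps,\qquad\widehat\Tail=\int_{L+dw}^\infty(\cc_Y(r)-1)\,dr.
\]

Let $w_0\ge1$ be the smallest power of two that is at least $100d\cdot\opt/K$. If $w_0\ge2\Lambda$, then $w\le w_0$. Otherwise, the grid of side $w_0$ separates $x$ and $y$ with probability at most $\|x-y\|_1/w_0\le d\|x-y\|_p/w_0$. Summing over the MST edges gives $\E[|Y_{w_0}|-1]\le K/100$. So $w\le w_0$ with probability at least $0.99$. If $1<w\le w_0$, then $w<200d\cdot\opt/K$, which is the bound on $L$.

Rounding changes each distance by at most $dw$. Thus $\cc_Y(r+dw)\le\cc(r)$ and $\cc(r+dw)\le\cc_Y(r)$ for all $r\ge0$. The first inequality gives $\widehat\Tail\le\Tail$. The second gives $\widehat\Tail\ge\Tail-2\eps L(\cc(L)-1)$. Finally, $L(\cc(L)-1)\le\opt$ by Proposition~\ref{prop:kruskal}.
\end{proof}

If $X$ is recovered we are done, so we fix $L$ and $\widehat\Tail$ as in the lemma. From now on, an additive error of $o(n^{1-\kappa})\cdot L$ is $o(\opt)$.

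\subsection{Light Points}

Let $A$ be the set obtained from $\lceil n^{1-2\kappa}\rceil$ independent uniform samples of $X$, and let $R(v)=\min_{a\in A}\|v-a\|_p$. We call $v\in X$ {\em $\rho$-light} if $R(v)\ge\rho$.

\begin{lemma}\label{lem:light}
Let $b=2n^{2\kappa}\ln n$. With probability at least $1-1/n$, every $v\in X$ has at most $b$ points of $X$ at distance less than $R(v)$.
\end{lemma}
\begin{proof}
If this fails for $v$, then $A$ misses the $\lceil b\rceil$ points nearest to $v$, with ties broken in a fixed way. That has probability at most $(1-b/n)^{n^{1-2\kappa}}\le n^{-2}$. Take a union bound over $v$.
\end{proof}

We fix a set $A$ with this property.

\section{An Offline Estimator for the MST Cost}\label{sec:offline}

\subsection{Discounting the Connections to the Sample}

\begin{definition}
For $v\in X\setminus A$, let $\rho(v)$ be the largest integer power of $1+\eps$ that is at most $\min\{R(v),L\}$. For $v\in A$, let $\rho(v)=0$. For $C\subseteq X$, let $\rho(C)=\min_{v\in C}\rho(v)$. A component $C$ of $G_r$ is {\em free} if $\rho(C)>\gamma r$, and $\free(r)$ is the number of free components.
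\end{definition}

Put $r_i=iL/n$ for $i\in[n]$. The quantity that we estimate is
\[
F=\frac Ln\sum_{i=1}^n\free(r_i).
\]

\begin{lemma}\label{lem:discount}
$\displaystyle\frac{\Head}{\gamma(1+\eps)}-(|A|+1)L\le F\le\Head$.
\end{lemma}
\begin{proof}
The upper bound holds because $\free(r)\le\cc(r)$ and $\cc$ is non-increasing.

For the lower bound, add a root $o$ to the complete graph on $X$ in two ways. In $\Gamma$ the edge $ov$ has weight $\rho(v)/\gamma$, and in $\Gamma'$ it has weight $L$. The edges of $\Gamma$ of weight at most $r$ form $\free(r)+1$ components. So $\free$ is non-increasing. It is also at most $n$, and it vanishes for $r\ge L$. By Proposition~\ref{prop:kruskal}, the MST of $\Gamma$ costs $\int_0^L\free(r)\,dr\le F+L$, and the MST of $\Gamma'$ costs $\Head$.

Take an MST of $\Gamma$. Replace each of its root edges $ov$ with $R(v)<L$ by the edge from $v$ to its nearest point of $A$ (by nothing, if $v\in A$). Then join all points of $A$ to $o$. The result is a connected spanning subgraph of $\Gamma'$. Each old root edge $ov$, replaced or not, now costs $\min\{R(v),L\}\le(1+\eps)\rho(v)$. Hence $\Head\le\gamma(1+\eps)(F+L)+|A|L$.
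\end{proof}

Fix an MST of $X$. Its edges of length at most $r$ form a spanning tree of each component $C$ of $G_r$. Let $\len(C)$ be the length of that tree. A free component is {\em long} if $\len(C)>\rho(C)/\eps$, and {\em short} otherwise.

\begin{lemma}\label{lem:long}
The long components contribute at most $\eps\,\opt$ to $F$.
\end{lemma}
\begin{proof}
A long component $C$ of $G_{r_i}$ contributes $L/n\le(L/n)\cdot\eps\len(C)/\rho(C)$. We charge $(L/n)\cdot\eps|e|/\rho(C)$ to each edge $e$ of its tree, where $|e|$ is the length of $e$.

Consider an edge $e$. Let $j$ be the last index at which it is charged, and let $C_j$ be the component that charges it then. Every component $C$ that charges $e$ is contained in $C_j$, so $\rho(C)\ge\rho(C_j)>r_j=jL/n$. The edge is charged at most $j$ times, and so its total charge is at most $\eps|e|$.
\end{proof}

\subsection{Exploring with Few Ball Queries}

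A pair $(\rho,r)$ is {\em active} if $\rho$ is a power of $1+\eps$, $r\in\{r_1,\dots,r_n\}$, and $\gamma r<\rho\le L$. We then also call the scale $\rho$ active. Active scales lie in $[L/n,L]$, so there are $O(\log n)$ of them. Put
\[
\bar\rho=\rho/\gamma+\eps\rho/2.
\]
Algorithm~\ref{alg:explore} explores $G_r$ through queries. The {\em exact answer} to a query at $x$ is $X\cap B(x,\bar\rho)$. The algorithm is also given a set $H_\rho$ of {\em hidden} points, at which it may not query.

\begin{algorithm}[h]
\caption{$\Explore(v)$, for an active pair $(\rho,r)$}\label{alg:explore}
\DontPrintSemicolon
$C\gets$ the list $(v)$; \ $Q\gets\emptyset$; \ $\mathit{Seen}\gets\emptyset$\;
\While{$C$ has an unprocessed point}{
 Let $x$ be the first such point, and mark it processed\;
 \If{no point of $Q$ is within distance $\eps\rho/2$ of $x$}{
  \lIf{$|Q|=t$ or $x\in H_\rho$}{\Return $0$}
  Query at $x$, add $x$ to $Q$, and add the answer to $\mathit{Seen}$\;
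 }
 \For{$u\in(\mathit{Seen}\setminus C)\cap B(x,r)$, in lexicographic order}{
  Append $u$ to $C$\;
  \lIf{$|C|>m$}{\Return $0$}
 }
}
\Return $1/|C|$ if $\rho(C)=\rho$, and $0$ otherwise\;
\end{algorithm}

The {\em exact run} from $v$ is the run with exact answers. Let $f(v)$ be its output, and let $\Phi(\rho,r)=\sum_{v\in X}f(v)$.

\begin{lemma}\label{lem:explore}
Let $C_v$ be the component of $v$ in $G_r$. The exact run queries only at points of $C_v$, and the following hold.
\begin{enumerate}
\item If $f(v)>0$, then $f(v)=1/|C_v|$, $|C_v|\le m$, and $\rho(C_v)=\rho$.
\item If $\rho(C_v)=\rho$, $C_v$ is short, $|C_v|\le m$, and $C_v\cap H_\rho=\emptyset$, then $f(v)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
When the inner loop starts, some $y\in Q$ is within distance $\eps\rho/2$ of $x$. Then $B(x,r)\subseteq B(y,\bar\rho)$, so all neighbors of $x$ have been seen. The exact run is therefore a breadth-first search of $C_v$ that may stop early. This proves everything except item 2.

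Under the hypotheses of item 2, the run can stop early only because $|Q|=t$. In that case $C_v$ contains $t+1$ points at mutual distance more than $\eps\rho/2$. A walk around the spanning tree of $C_v$ visits them all and returns to its start. Hence $2\len(C_v)>t\eps\rho/2=2\rho/\eps$, and $C_v$ is long, a contradiction.
\end{proof}

The next lemma states what a streaming algorithm has to provide.

\begin{lemma}\label{lem:reduction}
Suppose that for each active scale $\rho$, the possibly random set $H_\rho$ always contains at most $n^{1-2\kappa}$ points that are $\rho$-light. Suppose also that for each active pair we have an estimate $Z(\rho,r)$ with
\[
\E\,|Z(\rho,r)-\Phi(\rho,r)|=O(n^{1-5\kappa/4}).
\]
Let $\Est=\widehat\Tail+\frac Ln\sum_{(\rho,r)\text{ active}}Z(\rho,r)$. Then, with probability $1-o(1)$,
\[
(1/\gamma-5\eps)\,\opt\le\Est\le(1+\eps)\,\opt.
\]
In that case $\Est/(1/\gamma-5\eps)$ is a $(\gamma+O(\eps))$-approximation.
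\end{lemma}
\begin{proof}
Let $F^*=\frac Ln\sum_{(\rho,r)}\Phi(\rho,r)$. A component $C$ of $G_{r_i}$ is free exactly when $(\rho(C),r_i)$ is active. So $F^*\le F$ by item 1 of Lemma~\ref{lem:explore}.

Fix an active pair. At most $n/m$ components have more than $m$ points. A component with $\rho(C)=\rho$ consists of $\rho$-light points, so at most $n^{1-2\kappa}$ such components meet $H_\rho$. By item 2, every other short component with $\rho(C)=\rho$ contributes $1$ to $\Phi(\rho,r)$. There are $O(n\log n)$ active pairs, so Lemma~\ref{lem:long} gives
\[
F^*\ge F-\eps\,\opt-O(Ln^{1-2\kappa}\log n)=F-\eps\,\opt-o(\opt).
\]

Moreover, $\E\,|\Est-\widehat\Tail-F^*|=O(Ln^{1-5\kappa/4}\log n)=o(\opt)$. By Markov's inequality, this difference is at most $\eps\,\opt/2$ with probability $1-o(1)$. Note that $(|A|+1)L=o(\opt)$. Lemmas~\ref{lem:coarse} and~\ref{lem:discount} now give
\[
\frac{\Head+\Tail}{\gamma(1+\eps)}-4\eps\,\opt\le\Est\le\Head+\Tail+\frac\eps2\,\opt.
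\]
The claim follows from $\Head+\Tail=\opt+L$.
\end{proof}

\section{Streaming Implementation of the Estimator}\label{sec:algorithm}

We define the following objects for each power $\rho$ of $1+\eps$ in $[1/n,4d\Delta/\eps]$. This range contains every scale that can become active. We mostly omit $\rho$ from the notation.

\paragraph{The embedding.} We use random Fourier features \cite{RR07} with $p$-stable frequencies, as in \cite{Chr17}. Let $\xi$ be a random variable with $\E\,e^{\mathrm is\xi}=e^{-|s|^p}$, which exists for $p\le2$. Let $D=\lceil96\eps^{-4}\ln n\rceil$. Draw $\omega_1,\dots,\omega_D\in\R^d$ with independent coordinates distributed as $\eps^{1/p}\xi/\rho$. Define the unit vector
\[
\phi(x)=D^{-1/2}\big(\cos\ip{\omega_k,x},\ \sin\ip{\omega_k,x}\big)_{k\in[D]}\in\R^{2D}.
\]

\paragraph{The caps.} For $j\in[N]$ and $i\in[t]$, draw an independent standard Gaussian $g_{j,i}\in\R^{2D}$. Put
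\[
S_{j,i}=\{u\in[\Delta]^d:\ip{g_{j,i},\phi(u)}\ge\tau\},\qquad U_\rho=X\cap\bigcup_{j,i}S_{j,i}.
\]
Such caps are the locality-sensitive filters of near neighbor search \cite{BDGL16,ALRW17,Chr17}. They do not depend on the data, so $U_\rho$ can be sketched during the pass.

\paragraph{The residuals.} These are computed after the pass. Let $a_1,\dots,a_M$ be fresh uniform samples of $X$, and let $J$ be uniform in $\{0,\dots,M-1\}$. For each point $x$ we define subspaces $V_0(x)\subseteq\dots\subseteq V_M(x)$ of $\R^{2D}$. We write $h_k(x)$ for the orthogonal projection of $\phi(x)$ onto $V_k(x)^\perp$. Start with $V_0(x)=\{0\}$. For $k=1,\dots,M$, let
\[
w_k=h_{k-1}(a_k),\qquad
V_k(x)=\begin{cases}V_{k-1}(x)+\R w_k&\text{if }\ip{h_{k-1}(x),w_k}>\eta,\\ V_{k-1}(x)&\text{otherwise.}\end{cases}
\]
In the first case we say that $x$ is {\em updated} at step $k$. The {\em residual} of $x$ is $h(x)=h_J(x)$. It can be computed from $\phi(x)$ and $w_1,\dots,w_J$. The hidden points are
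\[
H_\rho=\{x:\|h(x)\|_2^2<\eps-4\eps^2\}.
\]

\paragraph{The weights.} Let
\[
W_{j,i}(x)=\exp\Big(\lambda\ip{g_{j,i},h(x)}-\tfrac12\lambda^2\|h(x)\|_2^2\Big).
\]
The {\em $j$-th sampled run} from $v$ executes $\Explore(v)$ with the following answers. If its $i$-th query is at $x$, it receives $X\cap S_{j,i}\cap B(x,\bar\rho)$, which can be read from $U_\rho$. Let $f_j(v)$ be the output of this run. Let $\Pi_j(v)$ be the product, over its queries, of the corresponding weights $W_{j,i}(x)$. Our estimate is
\begin{equation}\label{eq:Z}
Z(\rho,r)=\frac1N\sum_{j=1}^N\ \sum_{v\in X\cap S_{j,1}}f_j(v)\,\Pi_j(v).
\end{equation}

\begin{algorithm}[h]
\caption{The one-pass algorithm}\label{alg:main}
\DontPrintSemicolon
\textbf{Pre-processing:} draw the embedding and the caps of every scale\;
\textbf{Stream processing:} maintain the sketch of Lemma~\ref{lem:coarse}, samplers for $A$ and $a_1,\dots,a_M$, and a sparse recovery sketch of capacity $\lceil n^{1-\kappa}\rceil$ for each $U_\rho$\;
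\textbf{Post-processing:} if Lemma~\ref{lem:coarse} recovers $X$, return its MST cost\;
Recover $U_\rho$ for each active scale $\rho$, and fail on overflow\;
Compute $Z(\rho,r)$ by \eqref{eq:Z} for each active pair\;
\Return $\Est/(1/\gamma-5\eps)$, with $\Est$ as in Lemma~\ref{lem:reduction}\;
\end{algorithm}

We have already fixed $L$ and $A$. Three independent sources of randomness remain. Section~\ref{sec:residuals} treats the embeddings and then $(a_1,\dots,a_M,J)$. Section~\ref{sec:caps} treats the caps.

\section{Revealing the Embeddings and the Residuals}\label{sec:residuals}

\begin{lemma}\label{lem:embed}
For each scale $\rho$, with probability at least $1-1/n$, all $x,y\in X$ satisfy the following.
\begin{enumerate}
\item If $\|x-y\|_p\le\bar\rho$, then $\|\phi(x)-\phi(y)\|_2^2\le\eps-5\eps^2$.
\item If $\|x-y\|_p\ge\rho$, then $\|\phi(x)-\phi(y)\|_2^2\ge2\eps-2\eps^2$.
\end{enumerate}
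This remains true if the coordinates of the $\omega_k$ are stored modulo $2\pi$ with error at most $\eps^2/(16d\Delta)$.
\end{lemma}
\begin{proof}
Let $s=\|x-y\|_p/\rho$. We have $\|\phi(x)-\phi(y)\|_2^2=2-\frac2D\sum_k\cos\ip{\omega_k,x-y}$, and each cosine has mean $e^{-\eps s^p}$. By Hoeffding's inequality, their average is within $\eps^2/4$ of the mean, except with probability $2e^{-D\eps^4/32}\le2n^{-3}$. Since $x-y$ is an integer vector, rounding changes each cosine by at most $\eps^2/16$. So, with probability at least $1-1/n$, every pair satisfies
\[
\Big|\,\|\phi(x)-\phi(y)\|_2^2-2\big(1-e^{-\eps s^p}\big)\Big|\le\eps^2.
\]

As $2^{1/p}\le2$, we have $\bar\rho\le(1-6\eps)2^{-1/p}\rho$. In case 1, therefore, $s^p\le(1-6\eps)/2$, and $2(1-e^{-\eps s^p})\le\eps-6\eps^2$. In case 2, $2(1-e^{-\eps s^p})\ge2(1-e^{-\eps})\ge2\eps-\eps^2$.
\end{proof}

With probability $1-o(1)$, the conclusion holds at all $O(\log n)$ active scales. We fix such embeddings, and consider one active scale $\rho$.

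Call an ordered pair $(x,y)\in X^2$ {\em correlated} if $\ip{h(x),h(y)}>\eta$, where $x=y$ is allowed. Let $P$ be the number of correlated pairs. We bound it by an energy argument in the style of \cite{FK99}. Making most pairs nearly orthogonal is also the purpose of recentering in data-dependent hashing \cite{AR15}.

\begin{lemma}\label{lem:pairs}
Every point is updated at most $1/\eta^2$ times, and $\E[P]\le n^2/(\eta^2M)$.
\end{lemma}
\begin{proof}
Suppose that $x$ is updated at step $k$. Then $h_k(x)$ is an orthogonal projection of $h_{k-1}(x)$, and it is orthogonal to $w_k$. Since $\|w_k\|_2\le1$,
\[
\|h_{k-1}(x)\|_2^2-\|h_k(x)\|_2^2=\|h_{k-1}(x)-h_k(x)\|_2^2\ge\ip{h_{k-1}(x)-h_k(x),w_k}^2>\eta^2.
\]
The first claim follows from $\|h_0(x)\|_2=1$.

Let $P_k$ be the number of ordered pairs with $\ip{h_k(x),h_k(y)}>\eta$. Given $a_1,\dots,a_k$, the expected number of points of $X$ updated at step $k+1$ is $P_k/|X|$. Summing over the steps gives $\sum_{k=0}^{M-1}\E[P_k]/|X|\le|X|/\eta^2$. The second claim follows because $P=P_J$.
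\end{proof}

The next lemma is where the value $2^{1/p}$ matters.

\begin{lemma}\label{lem:hidden}
For every outcome of $a_1,\dots,a_M$ and $J$, the number of $\rho$-light points in $H_\rho$ is $O(n^{1/4}b)$. In particular, it is at most $n^{1-2\kappa}$.
\end{lemma}
\begin{proof}
Each $V_J(x)$ is spanned by at most $1/\eta^2$ of the vectors $w_1,\dots,w_M$. So at most $(M+1)^{1/\eta^2}=O(n^{1/4})$ subspaces occur. In the unit ball of each, choose an $\eps$-net of at most $(3/\eps)^{1/\eta^2}=O(1)$ points.

Let $x$ be hidden and $\rho$-light. The vector $\phi(x)-h(x)$ lies in the unit ball of $V_J(x)$. Assign $x$ to a net point $z\in V_J(x)$ within distance $\eps$ of this vector. As $h(x)$ is orthogonal to $V_J(x)$,
\[
\|\phi(x)-z\|_2^2\le\|h(x)\|_2^2+\eps^2<\eps-3\eps^2.
\]

Among the points assigned to $z$, choose a maximal set $x_1,\dots,x_k$ with mutual $\ell_p$ distances at least $\rho$. By item 2 of Lemma~\ref{lem:embed} and Lemma~\ref{lem:simplex},
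\[
k(k-1)(\eps-\eps^2)\le\sum_{i<j}\|\phi(x_i)-\phi(x_j)\|_2^2\le k^2(\eps-3\eps^2).
\]
Hence $k\le1/(2\eps)$. By maximality, every point assigned to $z$ is at distance less than $\rho\le R(x_i)$ from some $x_i$. By Lemma~\ref{lem:light}, at most $kb$ points are assigned to $z$. Summing over the net points proves the lemma.
\end{proof}

\begin{lemma}\label{lem:margin}
If $x\in X\setminus H_\rho$ and $u\in X\cap B(x,\bar\rho)$, then $\ip{\phi(u),h(x)}\ge\eps^2/2$.
\end{lemma}
\begin{proof}
Since $h(x)$ is an orthogonal projection of $\phi(x)$, we have $\ip{\phi(x),h(x)}=\|h(x)\|_2^2$. Therefore
\[
\ip{\phi(u),h(x)}=\|h(x)\|_2^2+\ip{\phi(u)-\phi(x),h(x)}\ge\frac{\|h(x)\|_2^2-\|\phi(u)-\phi(x)\|_2^2}2.
\]
By item 1 of Lemma~\ref{lem:embed}, the numerator is at least $(\eps-4\eps^2)-(\eps-5\eps^2)$.
\end{proof}

\section{Dealing with the Caps}\label{sec:caps}

Fix an active pair $(\rho,r)$ and the residuals. This fixes all exact runs. We first study one repetition $j$, and write $g_i,S_i,W_i,\Pi$ without the index $j$. For the analysis, we consider the sampled run from every $v\in X$, whether or not $v\in S_1$.

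\begin{lemma}\label{lem:weights}
For all $x,y\in X$, we have $\E[W_i(x)]=1$ and $\E[W_i(x)W_i(y)]=e^{\lambda^2\ip{h(x),h(y)}}$. If $x\notin H_\rho$ and $u\in X\cap B(x,\bar\rho)$, then $\E\big[W_i(x)\one[u\notin S_i]\big]\le\theta$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:tilt} with $a=\lambda h(x)$ and $a'=\lambda h(y)$. For the last claim, Lemma~\ref{lem:margin} gives $\ip{a,\phi(u)}\ge\lambda\eps^2/2=2\tau$.
\end{proof}

Let $x_1(v),\dots,x_{q(v)}(v)$ be the queries of the exact run from $v$, and let $C^*(v)$ be its final list. Then $q(v)\le t$, $|C^*(v)|\le m+1$, and no $x_i(v)$ is hidden. Define the event
\[
\mathcal E_v:\qquad C^*(v)\cap B(x_i(v),\bar\rho)\subseteq S_i\quad\text{for all }i\le q(v).
\]

\begin{lemma}\label{lem:coupling}
On $\mathcal E_v$, the sampled run from $v$ makes the same queries and gives the same output as the exact run. If also $f(v)>0$, then $v\in S_1$. Moreover,
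\[
\E[\Pi(v)]=1\qquad\text{and}\qquad\E\big[\Pi(v)\one[\mathcal E_v]\big]\ge1-t(m+1)\theta.
\]
\end{lemma}
\begin{proof}
Assume $\mathcal E_v$, and suppose that the two runs have the same $C$ and $Q$ when they start to process a point $x$. They make the same decision about stopping or querying at $x$. At the inner loop, $B(x,r)\subseteq B(x_i(v),\bar\rho)$ for some query $i$ already made. Every point that the exact run now appends lies in $C^*(v)\cap B(x_i(v),\bar\rho)$, so the sampled run has seen it. Conversely, the exact run has seen every point that the sampled run has. Both runs scan in lexicographic order, so they append the same points and stop at the same time. By induction, the runs agree. If $f(v)>0$, then $x_1(v)=v\in C^*(v)$, so $v\in S_1$.

Whether the sampled run makes an $i$-th query, and where, depends only on $g_1,\dots,g_{i-1}$. Given these, the $i$-th factor of $\Pi(v)$ has mean $1$, where an absent factor counts as $1$. Thus $\E[\Pi(v)]=1$.

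Finally, the runs agree on $\mathcal E_v$ and the $g_i$ are independent, so
\[
\E\big[\Pi(v)\one[\mathcal E_v]\big]=\prod_{i\le q(v)}\E\Big[W_i(x_i(v))\,\one\big[C^*(v)\cap B(x_i(v),\bar\rho)\subseteq S_i\big]\Big].
\]
By Lemma~\ref{lem:weights} and a union bound, each factor is at least $1-(m+1)\theta$.
\end{proof}

By the lemma, the inner sum in \eqref{eq:Z} equals $Y+Y'$, where
\[
Y=\sum_{v\in X}f(v)\,\Pi(v)\one[\mathcal E_v]\qquad\text{and}\qquad0\le Y'\le\sum_{v\in X}\Pi(v)\big(1-\one[\mathcal E_v]\big).
\]
The lemma also gives
\begin{equation}\label{eq:bias}
|\E[Y]-\Phi(\rho,r)|\le nt(m+1)\theta\qquad\text{and}\qquad\E[Y']\le nt(m+1)\theta.
\end{equation}
The first moment is all we need for $Y'$. For $Y$ we bound the second moment.

\begin{lemma}\label{lem:second}
$\E[Y^2]\le n^2e^{t\lambda^2\eta}+m^2Pe^{t\lambda^2}$.
\end{lemma}
\begin{proof}
We have $0\le Y\le\sum_{v:f(v)>0}\prod_{i\le q(v)}W_i(x_i(v))$. By independence and Lemma~\ref{lem:weights},
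\[
\E[Y^2]\le\sum_{v,v':\ f(v),f(v')>0}\ \ \prod_{i\le\min\{q(v),q(v')\}}\exp\big(\lambda^2\ip{h(x_i(v)),h(x_i(v'))}\big).
\]
Call $(v,v')$ {\em bad} if one of the pairs $(x_i(v),x_i(v'))$ is correlated. A pair that is not bad contributes at most $e^{t\lambda^2\eta}$. A bad pair contributes at most $e^{t\lambda^2}$, since residuals have norm at most $1$.

By Lemma~\ref{lem:explore}, if $f(v)>0$, then $v$ and all its queries lie in one component with at most $m$ points. So each correlated pair makes at most $m^2$ pairs bad.
\end{proof}

We now average over the repetitions and over the residuals.

\begin{lemma}\label{lem:error}
Over the choice of the residuals and the caps, $\E\,|Z(\rho,r)-\Phi(\rho,r)|=O(n^{1-5\kappa/4})$.
\end{lemma}
\begin{proof}
Given the residuals, $Z(\rho,r)$ is the average of $N$ independent copies of $Y+Y'$. By \eqref{eq:bias} and Lemma~\ref{lem:second}, its conditional mean absolute error is at most
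\[
\sqrt{\frac{n^2e^{t\lambda^2\eta}+m^2Pe^{t\lambda^2}}N}+2nt(m+1)\theta.
\]
By \eqref{eq:params}, the last term is $O(n^{1-8\kappa})$, and $n^2e^{t\lambda^2\eta}=n^{2+5\kappa/2}$. By Lemma~\ref{lem:pairs},
\[
m^2\,\E[P]\,e^{t\lambda^2}=O\big(n^{2+4\kappa-\eta^2/8}\big)=O(n^2),
\]
because $4\kappa=\eta^3/5<\eta^2/8$. Since $N\ge n^{5\kappa}$, Jensen's inequality bounds the mean of the square root by $O(n^{1-5\kappa/4})$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We analyze Algorithm~\ref{alg:main}.

\emph{Approximation.} With probability $0.99-o(1)$, the conclusions of Lemmas~\ref{lem:coarse} and~\ref{lem:light} hold, and that of Lemma~\ref{lem:embed} holds at every active scale. Lemmas~\ref{lem:hidden} and~\ref{lem:error} then verify the hypotheses of Lemma~\ref{lem:reduction}. So the value defined by \eqref{eq:Z} and Lemma~\ref{lem:reduction} is a $(2^{1/p}+O(\eps))$-approximation with probability $0.99-o(1)$.

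The algorithm can compute this value unless some active $U_\rho$ overflows. A point lies in a given cap with probability at most $\theta$, so $\E|U_\rho|\le nNt\theta=O(n^{1-5\kappa})$. The active scales are independent of the caps. By Markov's inequality, one of them overflows with probability $O(n^{-4\kappa}\log n)=o(1)$.

\emph{Precision.} We store the frequencies as in Lemma~\ref{lem:embed}. We store each Gaussian coordinate with $O(\log n)$ bits, clipped to $[-n,n]$. With probability $1-o(1)$, no clipping occurs at an active scale, and each stored Gaussian vector there is within distance $n^{-3}$ of the true one.

The membership of a point $u\in X$ in a cap then changes only if $|\ip{g_{j,i},\phi(u)}-\tau|\le n^{-3}$. This has probability $O(n^{-3})$, and there are $O(nN\log n)$ such tests at the active scales. So, with probability $1-o(1)$, none of them changes. A deleted point is tested in the same way as when it was inserted, so it cancels from the sketch. Each weight changes by a factor $e^{\pm\lambda n^{-3}}$. All terms of $\Est$ are nonnegative, so $\Est$ changes by a factor $1\pm o(1)$. Multiplying the output by $1+\eps$ absorbs this.

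\emph{Space.} There are $O(\log(nd\Delta))$ scales. Each stores $dD$ frequency coordinates, $2DNt$ Gaussian coordinates, and one sketch of capacity $\lceil n^{1-\kappa}\rceil$. We also store $O(n^{1-2\kappa}+M)$ samplers and the sketch of Lemma~\ref{lem:coarse}. All these sketches are linear. Since $M,N\le n^{1-\kappa}$ and $\log n\le d\log\Delta$, the total is $n^{1-\kappa}\poly(d\log\Delta)$ bits, where $\kappa=\Theta(\eps^{18})$.

Finally, we rescale $\eps$ by a constant and return the median of $O(\log n)$ independent copies. This succeeds with probability $1-1/n$.
\end{proof}

\section{The Matching Lower Bound}

In the Index problem, Alice holds $y\in\{0,1\}^k$ and sends one message to Bob. Bob holds $i\in[k]$ and must output $y_i$ with probability $2/3$. The message needs $\Omega(k)$ bits, even with shared randomness \cite{KNR99}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $s=\lceil18\eps^{-1}\ln n\rceil$. Draw binary vectors $u_1,\dots,u_n$ independently. Each consists of $s$ blocks of length $2/\eps$, with a single $1$ placed uniformly in each block. Two vectors share $\eps s/2$ ones in expectation. By a Chernoff bound, they share more than $\eps s$ with probability at most $e^{-\eps s/6}\le n^{-3}$. So we can fix the vectors in such a way that, in units of $s^{1/p}$,
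\[
\|u_a\|_p=1\qquad\text{and}\qquad(1-\eps)2^{1/p}\le\|u_a-u_{a'}\|_p\le2\quad\text{for }a\ne a'.
\]

Let $k=\lfloor\eps n\rfloor$. Alice inserts the point $(u_a,0)$ for each $a\in[k]$ with $y_a=1$, and sends the memory state to Bob. Bob inserts $(u_i,u_j)$ for all $j\in[n-k]$. There are at most $n$ points, and the dimension is $4s/\eps=O(\eps^{-2}\log n)$.

If $y_i=1$, the star centered at $(u_i,0)$ shows that $\opt\le(n-k)+2k\le(1+\eps)n$. If $y_i=0$, each point of Bob is at distance at least $(1-\eps)2^{1/p}$ from every other point. Root an MST and count the edges from Bob's points to their parents. This gives
\[
\opt\ge(n-k-1)(1-\eps)2^{1/p}\ge(1-2\eps)(1-\eps)2^{1/p}n.
\]
The ratio of the two bounds exceeds $(1-4\eps)2^{1/p}\ge2^{1/p}-8\eps$. So a $(2^{1/p}-8\eps)$-approximation determines $y_i$, and needs $\Omega(\eps n)$ bits. Rescaling $\eps$ proves the theorem.
\end{proof}

\section{A Second Pass}

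With two passes, a sampled point can collect its whole neighborhood. Caps and the factor $2^{1/p}$ are then unnecessary, and vertex sampling as in \cite{SSSV25,ABFS25} suffices.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We apply Lemma~\ref{lem:reduction} with $\kappa=1/(8t)=\eps^2/32$ and $\gamma=1/(1-\eps)$, so that $\bar\rho<\rho$. Let $H_\rho$ be the set of points that are not $\rho$-light. Let $\sigma\in[n^{-4\kappa},2n^{-4\kappa})$ be a power of $1/2$.

In the first pass, we run the sketch of Lemma~\ref{lem:coarse} and sample $A$. We also select each point with probability $\sigma$, using a $2t$-wise independent hash function. We recover the set $U$ of selected points of $X$ with capacity $\lceil n^{1-3\kappa}\rceil$. By Markov's inequality, it overflows with probability $o(1)$.

In the second pass, for each $x\in U$, we recover the points at distance less than $R(x)$ from $x$. By Lemma~\ref{lem:light}, capacity $\lceil b\rceil$ suffices for each. The total space is $n^{1-\kappa}\poly(d\log\Delta)$. We now know the exact answer to a query at any $x\in U\setminus H_\rho$, since $\bar\rho<\rho\le R(x)$.

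Fix an active pair, and let $Q(v)$ be the set of queries of the exact run from $v$. If $f(v)>0$, then $v\in Q(v)$. We start a run from each $v\in U$, and abandon it if it has to query outside $U$. This computes
\[
Z(\rho,r)=\sum_{v\in X}f(v)\,\sigma^{-|Q(v)|}\,\one[Q(v)\subseteq U],
\]
which has mean $\Phi(\rho,r)$. By Lemma~\ref{lem:explore}, the terms of one component of $G_r$ sum to at most $\sigma^{-t}$, and their sum has mean at most $1$. Nonzero terms of different components involve disjoint sets of at most $t$ points each, so they are uncorrelated. The variance is therefore at most $n\sigma^{-t}\le n^{3/2}$. The mean absolute error is at most $n^{3/4}\le n^{1-5\kappa/4}$.

Lemma~\ref{lem:reduction} gives a $(1+O(\eps))$-approximation with probability $0.99-o(1)$. We rescale $\eps$ and take a median as before.
\end{proof}

\appendix
\section{Two Standard Lemmas}

The first lemma is the inequality behind the classical bounds of Jung and Rankin.

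\begin{lemma}\label{lem:simplex}
For vectors $y_1,\dots,y_k,z$ in a Euclidean space, $\sum_{i<j}\|y_i-y_j\|_2^2\le k\sum_i\|y_i-z\|_2^2$.
\end{lemma}
\begin{proof}
The right side minus the left side equals $\|\sum_i(y_i-z)\|_2^2$.
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $g$ be a standard Gaussian vector, and let $W_a=\exp(\ip{g,a}-\|a\|_2^2/2)$. Then $\E[W_a]=1$ and $\E[W_aW_{a'}]=e^{\ip{a,a'}}$. If $y$ is a unit vector and $\ip{a,y}\ge2\tau\ge0$, then
\[
\E\big[W_a\one[\ip{g,y}<\tau]\big]\le e^{-\tau^2/2}.
\]
\end{lemma}
\begin{proof}
The two identities follow from $\E\,e^{\ip{g,a}}=e^{\|a\|_2^2/2}$. The weight $W_a$ is the density of the law of $g+a$ with respect to the law of $g$. So the last expectation equals $\Pr[\ip{g+a,y}<\tau]\le\Pr[\ip{g,y}<-\tau]\le e^{-\tau^2/2}$.
\end{proof}

\end{document}
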